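\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\title[The maximum of the characteristic polynomial]{The Maximum of the Characteristic Polynomial of Random Normal Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\dd}{\,\mathrm d^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\vec}[1]{\underline{#1}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Lip}{Lip}
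\DeclareMathOperator{\sign}{sign}

\begin{document}
\begin{abstract}
We study the characteristic polynomial of a random normal $N\times N$ matrix whose eigenvalues fill the interior of a polynomial curve. We prove that the maximum of its centred logarithm over a compact part of this interior is $\frac1{\sqrt2}(\log N-\frac34\log\log N)$ plus a term which converges in law to a randomly shifted Gumbel variable.

This establishes, in the bulk, the planar form of the conjecture of Fyodorov, Hiary and Keating. The Ginibre ensemble is a special case.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Around the year 2000, I.~Kostov, I.~Krichever, M.~Mineev-Weinstein, P.~Wiegmann and A.~Zabrodin \cite{KKMWZ} argued that the eigenvalues of a large random normal matrix $M$ spread uniformly over a domain whose area and exterior harmonic moments are the parameters of the potential. P.~Elbau and G.~Felder \cite{EF,E} made this a theorem for polynomial potentials with a cut-off. Elbau \cite{E} went on to study the orthogonal polynomials of the model, which are averages of characteristic polynomials. If $\mu$ is the uniform probability measure on the domain, the deviation from a homogeneous filling is recorded by the electrostatic potential
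\[ \psi_N(z)=\log|\det(z-M)|-N\int\log|z-\zeta|\d\mu(\zeta). \]

B.~Rider and B.~Vir\'ag \cite{RV}, and in general Y.~Ameur, H.~Hedenmalm and N.~Makarov \cite{AHM2}, showed that $\psi_N$ converges, as a distribution, to a Gaussian field with logarithmic covariance. This does not describe the largest values of $\psi_N$, which depend on all scales down to the distance between neighbouring eigenvalues.

For unitary matrices, Y.~Fyodorov, G.~Hiary and J.~Keating \cite{FHK} conjectured the behaviour of the corresponding maximum up to its fluctuations of order one. The leading term, the second term, tightness and convergence in law were proved successively in \cite{ABB}, \cite{PZ1}, \cite{CMN} and \cite{PZ2}. The last two works rest on the recursion for orthogonal polynomials on the circle.

In the plane, G.~Lambert \cite{L}, using the moment asymptotics of \cite{WW}, proved $\max\psi_N\sim\frac1{\sqrt2}\log N$ in the bulk of the Ginibre ensemble and predicted the finer behaviour. The leading order has since been obtained for Coulomb gases \cite{LLZ,P} and for matrices with independent entries \cite{CL}. For normal matrices, \cite{BDHK} established Fisher--Hartwig asymptotics and convergence to subcritical multiplicative chaos. To our knowledge, neither the second term nor tightness has been proved, even for the Ginibre ensemble.

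Here we prove the second term, tightness and convergence in law. For every polynomial potential whose eigenvalues fill a smooth Jordan domain, and every sufficiently regular compact set $U$ inside this domain, we show that
\[ \max_U\psi_N-\frac1{\sqrt2}\Big(\log N-\frac34\log\log N\Big) \]
converges in law to a Gumbel variable with an independent random shift (Theorem~\ref{t:main}). The shift is obtained from the limiting Gaussian field. Everything microscopic is contained in one universal constant. We do not treat sets $U$ which reach the boundary curve.

Our plan follows the work of M.~Bramson, J.~Ding and O.~Zeitouni \cite{BDZ} on the Gaussian free field: we find the exact tail of the maximum in a square, using barriers as in \cite{Br}, and then patch many squares together. That argument needs Gaussian increments and exact independence between scales, and eigenvalues have neither. The substitute is an estimate for Fredholm determinants with complex, slowly varying symbols. It yields a Gaussian comparison with small \emph{relative} error, simultaneously on all scales and jointly with an arbitrary function of the nearby eigenvalues. The use of band-limited functions in this comparison is borrowed from work on the zeta function \cite{ABR}.

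Section~1 introduces the model and reduces it locally to the infinite Ginibre process. Section~2 proves the Gaussian comparison. In Section~3 we determine the tail of the maximum in a square, and in Section~4 we state and prove the main theorem.

\section{The model}
\subsection{The eigenvalue distribution}
Let $D\subset\C$ be compact and
\[ V(z)=\frac1{t_0}\Big(|z|^2-2\RE\sum_{k=1}^{d+1}t_kz^k\Big),\qquad t_0>0. \]
The eigenvalues $z_1,\dots,z_N$ of the normal matrix model with cut-off $D$ have a density on $D^N$ proportional to $\e^{-N\sum V(z_i)}\prod_{i<j}|z_i-z_j|^2$. They form the determinantal process given by the orthogonal projection of $L^2(D)$ onto $\{p\,\e^{-NV/2}:\deg p<N\}$, see \cite[Section~1]{E}.

We assume throughout that the equilibrium measure $\mu$ has density $1/(\pi t_0)$ on the interior $D_+$ of an analytic Jordan curve, and that $\overline{D_+}$ lies in the interior of $D$. We also assume that
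\[ \check V(z)=2\int\log|z-\zeta|\d\mu(\zeta)+\mathrm{const}, \]
normalised by $\check V=V$ on $D_+$, satisfies $\check V<V$ on $D\setminus\overline{D_+}$. Theorem~4.1 of \cite{E} and its proof give these properties for small $t_0$. We use no smallness of $t_0$.

We write $B_\rho(a)$ for discs, $|B|$ for area, and $c,C$ for positive constants. Put
\[ \xi_N(f)=\sqrt2\Big(\sum_if(z_i)-N\int f\d\mu\Big),\qquad \la f,g\ra=\frac1{2\pi}\int_\C\nabla f\cdot\nabla g\dd z. \]
The form $\la\cdot,\cdot\ra$ is bilinear, also for complex functions.

\begin{proposition}[\cite{AHM2}]\label{p:clt}
For real $f\in C_c^\infty(\C)$, $\xi_N(f)$ converges in law to a Gaussian variable $\Phi(f)$ with mean $\frac{\sqrt2}{8\pi}\int_{D_+}\triangle f$ and variance $\la f^+,f^+\ra$. Here $f^+$ equals $f$ on $\overline{D_+}$ and is bounded and harmonic outside.
\end{proposition}

In \cite{AHM2} the potential is defined on all of $\C$. This makes no difference. Extend $V$ from a neighbourhood of $\overline{D_+}$ to a smooth, rapidly growing potential which exceeds $\check V$ off $\overline{D_+}$. In both models the one-point function is $O(N\e^{-N(V-\check V)})$. So all eigenvalues lie in that neighbourhood with probability tending to one, and on this event the models agree. For the same reason, our results hold for the Ginibre and elliptic Ginibre ensembles without cut-off.

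\begin{lemma}\label{l:subgauss}
For real Lipschitz $f$ we have
\[ \log\E\,\e^{\xi_N(f)-\E\xi_N(f)}\le\Lip(f)^2\max_{z\in D}|z|^2. \]
\end{lemma}
\begin{proof}
Reweighting by $\e^{s\xi_N(f)}$ gives the determinantal process of a projection $P_s$ onto weighted polynomials of degree less than $N$. Hence
\begin{align*}
\partial_s^2\log\E\,\e^{s\xi_N(f)}&=\iint(f(z)-f(w))^2|P_s(z,w)|^2\dd z\dd w\\
&\le2\Lip(f)^2\|(1-P_s)zP_s\|_2^2,
\end{align*}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The operator $(1-P_s)zP_s$ has rank at most one and norm at most $\max_D|z|$.
\end{proof}
In particular, the moments also converge in Proposition~\ref{p:clt}.

\subsection{Determinantal processes with nearby kernels}
We shall have to compare a determinantal process with a complex measure.

\begin{lemma}\label{l:tv}
Let $B\subset\C$ be a bounded Borel set, and let $K,K'$ be trace class operators on $L^2(B)$ with $0\le K\le1$. Let $\nu,\nu'$ be finite complex measures on the finite configurations in $B$. Assume that, whenever $|1+u|\le1$, the integrals of $\prod_z(1+u(z))$ against $\nu$ and $\nu'$ are $\det(1+uK)$ and $\det(1+uK')$. Then $\nu-\nu'$ has total variation at most $\e^{4\|K-K'\|_1}-1$.
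\end{lemma}
\begin{proof}
Let $a^*,a$ be the creation and annihilation operators on the antisymmetric Fock space over $L^2(B)$. Call a normal functional $\omega$ on its bounded operators quasi-free with symbol $S$ if
\[ \omega\big(a^*(u_1)\cdots a^*(u_n)a(v_n)\cdots a(v_1)\big)=\det\big((v_i,Su_j)\big)_{i,j=1}^n\qquad(n\ge0) \]
and $\omega$ vanishes on monomials with unequal numbers of $a^*$ and $a$. Then $\omega(\bigoplus_n(1+u)^{\otimes n})=\det(1+uS)$ for every contraction $1+u$. This follows by expansion if $u$ has finite rank, and by strong approximation in general. So the restriction of $\omega$ to multiplication operators is the measure attached to $S$. For $S=K$ there is such a functional of norm one, the quasi-free state, see \cite{Ly}.

For unit vectors $e,e'$ put $\mathcal DA=\{a^*(e),[a(e'),A]\}$, so that $\|\mathcal DA\|\le4\|A\|$. Applied to the monomial above, $\mathcal D$ deletes in all possible ways one $a^*(u_j)$ and one $a(v_i)$, with the factor $(-1)^{i+j}(v_i,e)(e',u_j)$. Since a determinant is affine under perturbations of rank one, $\omega+s\,\omega\circ\mathcal D$ is quasi-free with symbol $S+s\,e(e',\cdot)$. Apply this successively to the terms of the singular value decomposition of $K'-K$. The functionals converge in norm, and the limit differs from the initial state by at most $\prod_k(1+4s_k)-1$.
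\end{proof}

\subsection{The Ginibre process}
The Ginibre process is the determinantal process on $\C$ given by the orthogonal projection $P$ with kernel
\[ P(z,w)=\pi^{-1}\e^{z\bar w-|z|^2/2-|w|^2/2}. \]
It is translation invariant and has intensity $1/\pi$. Put $R_N=\sqrt{N/t_0}$.

\begin{proposition}\label{p:reduction}
Let $Q_1,\dots,Q_p\subset D_+$ be disjoint closed squares, and let $f$ be a real Lipschitz function which is harmonic near each of them. Reweight the law of the eigenvalues by $\e^{\xi_N(f)}$. Then the configurations $\{R_Nz_i\}\cap R_NQ_j$ are jointly within total variation distance $O(\e^{-cN})$ of independent Ginibre processes restricted to these squares.
\end{proposition}
\begin{proof}
We use the $\bar\partial$-method as in \cite{AHM1}. Let $W=NV-\sqrt2f$, and let $P_N$ project onto $\mathcal H=\{p\,\e^{-W/2}:\deg p<N\}\subset L^2(D)$. Near $Q_j$ we have $W=R_N^2|z|^2-2\RE F_j$ with $F_j$ holomorphic. For $w\in Q_j$ put
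\[ e_w(z)=\chi(z-w)\,\e^{\i\IM(F_j(w)-F_j(z))}R_N^2P(R_Nz,R_Nw), \]
where $\chi$ is a smooth radial cut-off of small fixed support, equal to one near $0$. By the mean value property, $P_Ne_w=(1+O(\e^{-cN}))P_N(\cdot,w)$.

Write $e_w=\chi(\cdot-w)u\,\e^{-W/2}$ with $u$ holomorphic. By \cite[Theorem~4.4.2]{H}, the equation $\bar\partial v=g$ with $g=u\,\bar\partial\chi(\cdot-w)$ has a solution with
\[ \int_\C|v|^2\e^{-(N-2)\check V}(1+|z|^2)^{-2}\dd z\le\int_\C|g|^2\e^{-(N-2)\check V}\dd z=O(\e^{-cN}). \]
Then $\chi(\cdot-w)u-v$ is a polynomial of degree less than $N$. As $\check V\le V$ on $D$, the function $e_w$ is within $O(\e^{-cN})$ of $\mathcal H$. Hence $\|P_N(\cdot,w)-e_w\|_{L^2}=O(\e^{-cN})$.

The restriction of $P_N$ to $\bigcup Q_j$ is $A^*A$, where $A$ has the kernel $P_N(z,w)$ with $w\in\bigcup Q_j$. Replacing this kernel by $e_w(z)$ changes $A^*A$ by $O(\e^{-cN})$ in trace norm and makes it block diagonal. Removing $\chi$ in each block costs the same, and leaves the scaled Ginibre kernel conjugated by a phase. Now apply Lemma~\ref{l:tv}.
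\end{proof}

\section{Linear statistics of the Ginibre process}
\subsection{Complex weights}
In this and the next section, $\P$ and $\E$ refer to the Ginibre process, and test functions have compact support. Let $\xi(f)=\sqrt2(\sum_zf(z)-\pi^{-1}\int f)$, the sum being over the points. These variables are centred and have the covariance
\[ \mathsf V(f,g)=\iint(f(z)-f(w))(g(z)-g(w))|P(z,w)|^2\dd z\dd w. \]
The forms $\mathsf V$ and $\la\cdot,\cdot\ra$ have the Fourier multipliers $\frac2\pi(1-\e^{-|k|^2/4})$ and $\frac1{2\pi}|k|^2$. Therefore
\begin{equation}\label{e:variance}
\mathsf V(f,\bar f)\le\la f,\bar f\ra,\qquad|\mathsf V(f,f)-\la f,f\ra|\le C\,\mathsf V(\nabla f,\nabla\bar f),
\end{equation}
where the last expression is summed over the components.

\begin{definition}
For a Lipschitz function $f$ put
\[ \delta_f(z)=\operatorname*{ess\,sup}_w|\nabla f(w)|\e^{-|z-w|/4},\qquad\|f\|_*=\|\delta_f\|_{L^3}+\mathsf V(\nabla f,\nabla\bar f)^{1/2}. \]
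A real function $f$ is elementary of scale $\rho\ge1$ if $\nabla f$ is bounded by $C/\rho$, is supported in a disc of radius $C\rho$, and has total variation at most $C$.
\end{definition}
We have $\delta_f(w)\le\e^{|z-w|/4}\delta_f(z)$, and so $\sup\delta_f\le C\|f\|_*$. Also, $\mathsf V(\nabla f,\nabla\bar f)$ is at most $C\|\nabla f\|_\infty$ times the total variation of $\nabla f$. Thus an elementary function of scale $\rho$ has $\|f\|_*\le C\rho^{-1/3}$.

\begin{proposition}\label{p:szego}
There is $\eps_0>0$ with the following property. Let $f$ be complex with $\|f\|_*\le\eps_0$. Let $F$, $|F|\le1$, be a function of the points in a bounded set $B$ with $|B|\sup_B\delta_f\le1$. Then
\[ \E\big[F\e^{\xi(f)}\big]=\e^{\frac12\la f,f\ra+O(\|f\|_*^2)}\Big(\E F+O\big(|B|\sup\nolimits_B\delta_f\big)\Big). \]
The case $B=\emptyset$, $F=1$ is included.
\end{proposition}
\begin{proof}
Put $\phi=\sqrt2f$ and $\delta=\delta_f$. The idempotent $A=\e^\phi P\e^{-\phi}$ differs from $P$ by an operator $E$ with kernel $P(z,w)(\e^{\phi(z)-\phi(w)}-1)$, and
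\[ |E(z,w)|\le C\delta(z)\e^{-2|z-w|}. \]
The function $\omega(z)=\e^{-|z|}(1+|z|)^{-3}$ satisfies $\omega*\omega\le C\omega$. So for small $\eps_0$ the Neumann series shows that $\|E\|<1$ and that $(1+E)^{-1}-1$ has a kernel bounded by $C\omega(z-w)$.

Since $1+E=A+(1-P)$ is invertible, $L^2$ is the sum of $\operatorname{ran}A$ and $\ker P$. The sum is direct, because a vector $y$ in both spaces satisfies $y=Ey$. The projection onto $\operatorname{ran}A$ along $\ker P$ is
\[ K_\phi=A(1+E)^{-1}=P+(1-P)E(1+E)^{-1}. \]
Consequently
\begin{equation}\label{e:kernel}
|K_\phi(z,w)-P(z,w)|\le C\delta(z)\e^{-|z-w|}.
\end{equation}

As $\operatorname{ran}A=\e^\phi\operatorname{ran}P$, the operator $1-P+\e^\phi P$ is invertible and $K_\phi=\e^\phi P(1-P+\e^\phi P)^{-1}$. Hence $\E\,\e^{\sum\phi}=\det(1-P+\e^\phi P)$ is not zero, and
\[ \E\Big[\e^{\sum\phi}\prod(1+u)\Big]=\det(1+uK_\phi)\;\E\,\e^{\sum\phi}. \]
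So the reweighted complex measure is determinantal with the idempotent kernel $K_\phi$. The same holds for $s\phi$, $0\le s\le1$, and \eqref{e:kernel} gives
\begin{align*}
\partial_s^2\log\E\,\e^{s\xi(f)}&=\iint(f(z)-f(w))^2K_{s\phi}(z,w)K_{s\phi}(w,z)\dd z\dd w\\
&=\mathsf V(f,f)+O(\|\delta\|_{L^3}^3).
\end{align*}
Together with \eqref{e:variance}, this proves the claim for $F=1$.

Finally $K_\phi-P=(K_\phi-P)P$, so that
\[ \|\one_B(K_\phi-P)\one_B\|_1\le\|\one_B(K_\phi-P)\|_2\|P\one_B\|_2\le C|B|\sup\nolimits_B\delta. \]
Lemma~\ref{l:tv} gives the general case.
\end{proof}

\subsection{Comparison with Gaussian vectors}
For real $g$ we write
\[ \E_g[\,\cdot\,]=\e^{-\frac12\la g,g\ra}\,\E\big[\e^{\xi(g)}\,\cdot\,\big], \]
and $\P_g$ for the corresponding measure. Fix a constant $C_0$, and then a sufficiently large constant $L$. Consider a real function $g$ and elementary functions $f_1,\dots,f_n$ of scales $\rho_i\ge\e^L$ such that
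\[ \la f_i,f_j\ra=h_i\delta_{ij},\quad1\le h_i\le C_0,\quad|\la g,f_i\ra|\le C_0,\quad\|g\|_*\le\eps_0/2. \]
Assume that no interval $[\rho,\e\rho]$ contains more than $C_0$ of the scales.

Let $\vec\xi=(\xi(f_i))_i$. Let $\vec\eta$ have independent Gaussian coordinates with means $\mu_i=\la g,f_i\ra$ and variances $h_i$. For $\mathcal A\subset\R^n$ let $\mathcal A^r$ be the $r$-neighbourhood in the $\ell^1$-norm, and let $\mathcal A^{-r}$ be the set of points whose $r$-neighbourhood lies in $\mathcal A$. For subsets of $\R^n\times\R$ these operations act on the first factor. Put
\[ \Pi(\mathcal A)=\sum_{k\ge1}\e^{-k}\,\P(\vec\eta\in\mathcal A^k). \]

\begin{proposition}\label{p:compare}
With constants independent of $n$, the following holds.
\begin{enumerate}
\item[(i)] $\P_g(\vec\xi\in\mathcal A)\le C\,\Pi(\mathcal A)$.
\item[(ii)] Let $\Theta$ be a real function of the points in $B$, and $\Theta'$ a copy of it independent of $\vec\eta$. Put $\rho=\min\rho_i$ and
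\[ \eps=C(\rho^{-c}+\|g\|_*^2),\qquad\eps_*=\e^{-\rho^c}+|B|\sup_B\Big(\delta_g+\sum_i\rho_i^{1/5}\delta_{f_i}\Big), \]
and assume $\eps_*\le c$. If $\mathcal A\subset\R^n\times\R$ has the projection $\mathcal A_0\subset\R^n$, then $\P_g((\vec\xi,\Theta)\in\mathcal A)$ lies between the two numbers
\[ (1\pm\eps)\,\P\big((\vec\eta,\Theta')\in\mathcal A^{\pm\eps}\big)\pm C\eps_*\Pi(\mathcal A_0). \]
\end{enumerate}
\end{proposition}
\begin{proof}
On the $i$-th axis, divide $\{|y|\le\rho_i^{1/40}\}$ into \emph{short} intervals of a length $w_i\asymp\rho_i^{-1/10}$, and the rest into \emph{long} intervals of length one. Let $\mathcal Q=\prod\mathcal Q_i$ be a box of this grid. Let $y_i$ be the point of $\overline{\mathcal Q_i}$ closest to $0$, and $J$ the set of long sides. Put $g'=g+\sum\zeta_if_i$, where
\[ \zeta_i=(y_i-\mu_i)/h_i\quad(i\notin J),\qquad\zeta_i=\sign(y_i)\rho_i^{1/40}/C_0\quad(i\in J). \]
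For a function $0\le F\le1$ of the points in $B$, passing from $g$ to $g'$ gives
\begin{multline}\label{e:tilt}
\E_g[F;\vec\xi\in\mathcal Q]\le\e^{C\rho^{-1/20}}\prod_{i\notin J}\e^{-(y_i-\mu_i)^2/2h_i}\prod_{i\in J}\e^{-c\rho_i^{1/40}|y_i|}\\
\times\E_{g'}\Big[F\prod_{i\notin J}\one_{\mathcal Q_i}(\xi_i)\Big].
\end{multline}
If $J=\emptyset$, the reverse inequality holds with $\e^{-C\rho^{-1/20}}$.

Proposition~\ref{p:szego} applies to $g'+\i\sum_{i\notin J}\omega_if_i$ whenever $|\omega_i|\le\rho_i^{1/5}$, since the norm of this function is at most $\|g\|_*+C\rho^{-2/15}$. Let $\varphi_i$, $i\notin J$, be integrable functions with Fourier support in these intervals. By Fourier inversion,
\begin{multline*}
\E_{g'}\Big[F\prod\varphi_i(\xi_i)\Big]=\E F\prod\int\varphi_i(y)\frac{\e^{-(y-y_i)^2/2h_i}}{\sqrt{2\pi h_i}}\d y\\
+O\Big((\eps\,\E F+\eps_*)\prod\frac{\|\varphi_i\|_{L^1}}{\sqrt{2\pi h_i}}\Big).
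\end{multline*}
Selberg's functions \cite{V} provide $\varphi_i^-\le\one_{\mathcal Q_i}\le\varphi_i^+$ with this Fourier support and $\int(\varphi_i^+-\varphi_i^-)=4\pi\rho_i^{-1/5}\le Cw_i\rho_i^{-1/10}$. We use them in the inequalities
\[ \prod_i\varphi_i^+-\sum_j(\varphi_j^+-\varphi_j^-)\prod_{i\ne j}\varphi_i^+\le\prod_i\one_{\mathcal Q_i}\le\prod_i\varphi_i^+. \]
The relative errors are summable over $i$. So the last factor in \eqref{e:tilt} equals $((1+O(\eps))\E F+O(\eps_*))\prod_{i\notin J}w_i/\sqrt{2\pi h_i}$. We conclude that
\begin{align}
\E_g[F;\vec\xi\in\mathcal Q]&=\big((1+O(\eps))\E F+O(\eps_*)\big)\P(\vec\eta\in\mathcal Q)\quad\text{if }J=\emptyset,\label{e:short}\\
\P_g(\vec\xi\in\mathcal Q)&\le C\prod_{i\notin J}\P(\eta_i\in\mathcal Q_i)\prod_{i\in J}\e^{-c\rho_i^{1/40}|y_i|}.\label{e:long}
\end{align}

Fix $J$ and the long sides, and sum \eqref{e:long} over the boxes which meet a set $\mathcal A_0\subset\R^n$. For $i\in J$ we have $\P(|\eta_i|\le3C_0)\ge\frac12$. So the sum is at most
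\[ C\,\P(\vec\eta\in\mathcal A_0^k)\prod_{i\in J}2\e^{-c\rho_i^{1/40}|y_i|},\qquad k=1+2\sum_{i\in J}|y_i|, \]
and $\P(\vec\eta\in\mathcal A_0^k)\le\e^{k+1}\Pi(\mathcal A_0)$. Summing over $J$ and the long sides gives (i). It also shows that the boxes with $J\neq\emptyset$ contribute at most $C\e^{-\rho^c}\Pi(\mathcal A_0)$. The same bound holds with $\vec\eta$ in place of $\vec\xi$.

The boxes with $J=\emptyset$ have diameter at most $\eps$. For each of them use \eqref{e:short}, with $F$ the indicator that $\mathcal Q\times\{\Theta\}$ meets $\mathcal A$, respectively lies in $\mathcal A$. This gives (ii).
\end{proof}

\subsection{Brownian motion above a curve}
Fix $\alpha=\frac1{20}$. Given $T,\ell\ge1$, choose a partition $0=s_0<\dots<s_n=T$ with steps in $[1,2]$ and put
\[ \kappa_i=\big(\ell+\min\{s_i,T-s_i\}\big)^\alpha. \]
Estimates of the following kind go back to \cite{Br}.

\begin{lemma}\label{l:ballot}
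Let $\beta$ be a Brownian motion started at $u$, and let $|\theta|\le3$. Let $p(u,v)$ be the density of $\beta_T$ at $v$ on the event that $\beta_{s_i}\ge\theta\kappa_i$ for all $i$. Then
\begin{enumerate}
\item[(i)] $p(u,v)\le C(|u|+\ell^\alpha)(|v|+\ell^\alpha)T^{-3/2}$;
\item[(ii)] $p(u,v)=(\sqrt{2/\pi}+O(\ell^{-\alpha}))\,uvT^{-3/2}$ for large $T$, if $\ell$ is fixed and $u,v\ge\ell^{2\alpha}$ stay bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on $\beta_T=v$. The concave function
\[ k(s)=(\ell+s)^\alpha+(\ell+T-s)^\alpha-(\ell+T)^\alpha \]
satisfies $(1-\alpha)\kappa_i\le k(s_i)\le\kappa_i$ and $k(0)=k(T)=\ell^\alpha$. Our event contains $\{\beta>4k\}$. Conversely, given values $\beta_{s_i}\ge-3\kappa_i$, the independent bridges between them stay above $-C_1k$ with probability at least $1-\frac1{2\ell}$, if $C_1$ is large. So we need an upper bound for $\P(\beta+\lambda k>0)$ when $\lambda=C_1$, and a lower bound when $\lambda=-4$.

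Let $\beta'$ be the bridge from $u'=u+\lambda\ell^\alpha$ to $v'=v+\lambda\ell^\alpha$, and $l$ the linear function with these end values. We may assume $u',v'>0$. By the Cameron--Martin formula,
\[ \P(\beta+\lambda k>0)=\big(1-\e^{-2u'v'/T}\big)\,\E\Big[\e^{\lambda\int|k''|(\beta'-l)-\frac{\lambda^2}2\int k'^2}\Bigm|\beta'>0\Big]. \]
Conditioned to be positive, $\beta'$ is the modulus of a three-dimensional Brownian bridge with a random end point on a sphere. Hence $\beta'-l\le|b|$, where $b$ is a three-dimensional bridge from $0$ to $0$. Now $\int|k''|\sqrt{\min\{s,T-s\}}\d s$ and $\int k'^2$ are $O(\ell^{\alpha-1/2})$. So the conditional expectation is at most $1+C\ell^{\alpha-1/2}$ for $\lambda=C_1$, and at least $\exp(-C\ell^{\alpha-1/2})$ for $\lambda=-4$. Multiplying by the density of $\beta_T$ gives both claims.
\end{proof}

\section{The potential in a square}
\subsection{Circle averages}
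Fix $b\ge20$ and put $Q=(-b,b)^2$ and $Q'=[10-b,b-10]^2$. Let $\varrho(z)$ be the conformal radius of $Q$ at $z$. Constants, including $C_0$ and $L$, may now depend on $b$. Let $R=\e^\tau$ be large. Let $G$ be the Green function of $RQ$, with singularity $-\log|z-\zeta|$ and extended by zero. We study the field
\[ X(z)=\xi(f^z),\qquad f^z=-G(z,\cdot). \]
The function $X+|z|^2/\sqrt2$ is subharmonic on $RQ$.

All centres below lie within distance $6R$ of $RQ'$. For $s\ge0$, let $X_s(z)=\xi(f_s^z)$ be the average of $X$ over the circle $\partial B_{\e^{\tau-s}}(z)$. Thus $f^z_s=f^z+\log^+(\e^{\tau-s}/|\cdot-z|)$, and
\begin{equation}\label{e:cov}
\begin{split}
\la f_s^z,f_{s'}^z\ra&=\min\{s,s'\}+\log\varrho(z/R),\\
\la f_s^z,f_{s'}^w\ra&=\min\{s,s',\tau-\log|z-w|\}+O(1).
\end{split}
\end{equation}
Along a partition, the functions $f_0^z$ and $f^z_{s_i}-f^z_{s_{i-1}}$ are orthogonal and elementary of scales $R$ and $\e^{\tau-s_i}$. In particular $\|f^z_s\|_*\le C\e^{(s-\tau)/3}$.

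Let $\bar X_s(z)$ be the average of $X_s$ over the disc $B_{\e^{\tau-s}}(z)$. Then $X_s(z)-\bar X_s(z)=\xi(e_s^z)$, where $e^z_s$ is bounded and elementary of scale $\e^{\tau-s}$, and $\la e_s^z,f^w_{s'}\ra=O(1)$. We abbreviate the index $\tau-L$ by $*$. Subharmonicity gives
\begin{equation}\label{e:subharm}
X(z)\le\bar X_*(z)+C.
\end{equation}

Let $1\le T\le\tau-L$, $\ell,x\ge1$ and $1\le\gamma\le3$. For a point $a$ define the depths
\[ d_i=\gamma s_i+x-X_{s_i}(a),\qquad\bar d_i=\gamma s_i+x-\bar X_{s_i}(a), \]
and the events
\[ \mathcal B_q=\big\{\max\{d_i,\bar d_i\}\ge-q-\kappa_i\text{ for all }i,\ \ d_n\le q\big\}. \]

\begin{lemma}\label{l:spine}
Let $g$ be real with $\|g\|_*\le\eps_0/4$. Assume $\la g,f^a_{s_i}\ra=\gamma s_i+O(1)$ and $\la g,e^a_{s_i}\ra=O(1)$ for all $i$. Then, for $q\ge\ell$,
\[ \P_g(\mathcal B_q)\le C(x+q)q^2T^{-3/2}. \]
For the part of $\mathcal B_q$ on which $\xi(e^a_{s_i})>\kappa_i$ for some $i$, the bound holds with an extra factor $\e^{-\ell^\alpha/2}$.
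\end{lemma}
\begin{proof}
Let $\mathcal B'_q=\{d_i\ge-q-2\kappa_i\text{ for all }i,\ d_n\le q\}$. Apply Proposition~\ref{p:compare}(i) to $X_0(a)$ and the increments of $X_{s_i}(a)$. In the Gaussian model, $(d_i)$ is within $O(1)$ of a Brownian motion started at $x$ plus a Gaussian variable of bounded variance. Passing to the $k$-neighbourhood replaces $q$ by $q+k$. So Lemma~\ref{l:ballot}(i) gives
\[ \P_g(\mathcal B_q')\le C\sum_k\e^{-k}(x+q+k)(q+k)^2T^{-3/2}\le C(x+q)q^2T^{-3/2}. \]
The same holds with $g+e^a_{s_i}$ in place of $g$.

Let $E=\max_i(\xi(e^a_{s_i})-\kappa_i)$. On $\{E\le0\}$ the event $\mathcal B_q$ implies $\mathcal B_q'$. On $\{p<E\le p+1\}$, with an integer $p\ge0$, it implies $\mathcal B'_{q+p+1}$, and then
\[ \P_g(\mathcal B_q,\ p<E\le p+1)\le C\sum_i\e^{-p-\kappa_i}\,\P_{g+e^a_{s_i}}(\mathcal B'_{q+p+1}). \]
Sum over $p$ and use $\sum_i\e^{-\kappa_i}\le C\e^{-\ell^\alpha/2}$.
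\end{proof}

\subsection{An upper bound}
Put $m_s=2s-\frac34\log(1+s)$. Let $\mathcal M_s$ be the maximum of $\bar X_s$ over the points within distance $4\e^{\tau-s}$ of $RQ'$.

\begin{proposition}\label{p:upper}
For $0\le T\le\tau-L$ and $y\ge1$,
\[ \P(\mathcal M_T>m_T+y)\le Cy\e^{-2y},\qquad\P\Big(\max_{RQ'}X>m_\tau+y\Big)\le Cy\e^{-2y}. \]
\end{proposition}
\begin{proof}
By \eqref{e:subharm} it suffices to prove the first bound. If $\mathcal M_T>m_T+y$, then
\begin{equation}\label{e:jensen}
\e^{2(T-\tau)}\int\big(X_T(w)-m_T-y+1\big)_+\dd w\ge1,
\end{equation}
where $w$ runs over the points within distance $5\e^{\tau-T}$ of $RQ'$. Proposition~\ref{p:szego} bounds the probability of this by $C\exp(2T+\frac12\lambda^2T-\lambda(m_T+y))$ for $2\le\lambda\le3$. With $\lambda=2$ this settles $T\le1$. It also shows that
\[ A=\sup_{T,y}\ y^{-1}\e^{2y}\,\P(\mathcal M_T>m_T+y) \]
is finite for fixed $\tau$. With $\lambda=2+T^{-1/2}$ it settles $y\ge2\sqrt T\log(1+T)$.

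In the remaining case put $\gamma=m_T/T$. Then $\e^{-\gamma y}\le C\e^{-2y}$, and $m_s\le\gamma s$ on $[0,T]$ by convexity. Let $\mathcal E$ be the event that $\mathcal M_{s_i}\le\gamma s_i+y+\kappa_i$ for all $i<n$. If $\ell$ is a large constant, then
\[ \P(\mathcal E^c)\le A\sum_i(y+\kappa_i)\e^{-2y-2\kappa_i}\le\tfrac12Ay\e^{-2y}. \]
On $\mathcal E$, every $w$ in \eqref{e:jensen} has $\bar d_i\ge-\kappa_i$ for $i<n$, where the depths are taken with $x=y$. Use $g=\gamma f_T^w$ and split according to $-q<d_n\le1-q$. Lemma~\ref{l:spine} gives
\[ \E\big[(1-d_n)_+;\mathcal E\big]\le C\e^{-\gamma^2T/2-\gamma y}\sum_{q\ge0}(1+q)\e^{-q}\,\P_g(\mathcal B_{q+\ell})\le C\e^{-2T}y\e^{-2y}, \]
because $\e^{-\gamma^2T/2}\le CT^{3/2}\e^{-2T}$. By \eqref{e:jensen} we obtain $A\le\frac12A+C$, with $C$ independent of $\tau$.
\end{proof}

\subsection{The tail of the maximum}
For a closed set $A\subset Q'$ and a continuous function $x$ on $Q'$ put
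\begin{align*}
p_\tau(A,x)&=\P\big(X(Rz)>m_\tau+x(z)\text{ for some }z\in A\big),\\
I(A,x)&=\int_Ax\,\e^{-2x}\varrho^2\dd z.
\end{align*}

\begin{theorem}\label{t:tail}
There are a constant $c_*>0$, independent of $b$, and a function $\omega$ with $\omega(x_0)\to0$ as $x_0\to\infty$, such that the following holds for large $x_0$. If $|\partial A|=0$ and $x_0\le x\le2x_0$, then
\[ \limsup_{\tau\to\infty}|p_\tau(A,x)-c_*I(A,x)|\le\omega(x_0)\big(I(A,x)+\e^{-2x_0}\big). \]
\end{theorem}

For the proof, let $\ell$ be large and $x_0\ge\ell$. All estimates hold for $\tau$ large in terms of $\ell$ and $x$. Put
\[ T=\tau-\ell,\qquad\gamma=m_\tau/\tau,\qquad\rho=\ell^{-9}\e^\ell,\qquad\mathcal N=x_0\e^{-2x_0-\ell^\alpha/4}. \]
Then $\gamma\to2$ and $\e^{-\gamma^2\tau/2}\sim\tau^{3/2}\e^{-2\tau}$.

Extend $x$ continuously with the same bounds, and write $x(a)$ for $x(a/R)$. The depths at $a$ are formed with $x(a)$, and $v=v(a)$ denotes the last depth $d_n$. A point $z$ is \emph{high} if $X(z)>m_\tau+x(z)$. Let $\mathcal H(a)$ be the event that $B_\rho(a)$ contains a high point. On this disc $x=x(a)+o(1)$. By \eqref{e:subharm} and Jensen's inequality, a high point $z\in B_\rho(a)$ satisfies
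\begin{equation}\label{e:high}
1\le C\int_{B_{\e^L}(z)}\e^{\lambda(X_*(w)-m_\tau-x(a))}\dd w\qquad(1\le\lambda\le3).
\end{equation}

We first isolate the part of the field which comes from nearby points. Let $\chi$ be a standard radial cut-off which is one for $|\zeta|\le(1-2\ell^{-6})\e^\ell$ and zero for $|\zeta|\ge(1-\ell^{-6})\e^\ell$. Put
\[ Y^a(z)=\xi\big(\chi(\cdot-a)\log(\e^{-\ell}|\cdot-z|)\big),\qquad\Theta_a=\sup_{B_\rho(a)}Y^a. \]
The law of $\Theta_a$ depends only on $\ell$. So the same is true of
\[ \phi_\ell(v)=\sqrt{\frac2\pi}\,\frac{\e^{2\ell+2v}}{\pi\rho^2}\,\P(\Theta_a>2\ell+v)\quad\text{and}\quad c_\ell=\int_{\ell^{2\alpha}+1}^\ell v\,\phi_\ell(v)\d v. \]

\begin{lemma}\label{l:local}
We have $\phi_\ell\le C\ell^{-1/2}$ on $\R$, and $c_\ell\ge\e^{-C\ell}$.
\end{lemma}
\begin{proof}
For $w\in B_{2\rho}(a)$, let $Y_*(w)=\xi(\varphi)$ be the average of $Y^a$ over $\partial B_{\e^L}(w)$. Then $\la\varphi,\varphi\ra=\ell+O(1)$ and $\|\varphi\|_*\le C\e^{-L/3}$. As in \eqref{e:subharm}, the event $\Theta_a>y$ implies $\int_{B_{2\rho}(a)}(Y_*-y+C)_+\ge1$. The function $(s+C)_+\e^{-2s}$ has an integrable majorant with Fourier support in $[-1,1]$. Proposition~\ref{p:szego} for $(2+\i\omega)\varphi$ therefore gives
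\[ \E(Y_*(w)-y+C)_+\le C\e^{2\ell-2y}\int_{-1}^1\e^{-\ell\omega^2/2}\d\omega. \]
This proves the first claim.

For the second, $\Theta_a\ge Y_*(a)$, and $\E\,\e^{\lambda Y_*(a)}=\e^{\lambda^2\ell/2+O(1)}$ for $\lambda=8,16$. The Paley--Zygmund inequality for $\e^{8Y_*(a)}$ gives $\P(\Theta_a>4\ell-C)\ge c\,\e^{-64\ell}$.
\end{proof}

The remainder $E_a(z)=X(z)-X_T(a)-Y^a(z)$ is harmonic on $B_{2\rho}(a)$.

\begin{lemma}\label{l:negligible}
\mbox{}
\begin{enumerate}
\item[(i)] Consider the event that $\mathcal H(a)$ occurs, that $\bar d_i\ge-\kappa_i$ for all $i$, and that either $v>\ell$ or $d_i<-2\kappa_i$ for some $i$. Its probability is at most $C\rho^2\e^{-2\tau}\mathcal N$.
\item[(ii)] $\P\big(\mathcal B_\ell,\ \sup_{B_\rho(a)}|E_a|>1/\ell\big)\le\e^{-\ell^2/2}x(a)\e^{-2x(a)-2\tau}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On $\{v\le\ell\}$, the event lies in $\mathcal B_\ell$ and has $\xi(e^a_{s_i})>\kappa_i$ for some $i$. Use \eqref{e:high} with $\lambda=\gamma$, enlarging the domain of integration to $B_{2\rho}(a)$, and then Lemma~\ref{l:spine} with $g=\gamma f_*^w$. This gives the bound
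\[ C\rho^2\e^{-\gamma^2\tau/2-\gamma x(a)}\,\e^{-\ell^\alpha/2}x(a)\ell^2T^{-3/2}. \]

On $\{v>\ell\}$, take $\lambda=\gamma+\ell^{-1/2}$ and $g=\gamma f_*^w+\ell^{-1/2}(f_*^w-f_T^a)$. Then
\[ \lambda(X_*(w)-m_\tau-x(a))=\xi(g)-\gamma^2\tau-\gamma x(a)-\gamma\sqrt\ell-v/\sqrt\ell, \]
and $\frac12\la g,g\ra=\frac12\gamma^2\tau+\gamma\sqrt\ell+O(1)$. The part with $q-1<v\le q$ lies in $\mathcal B_q$. So we obtain the bound
\[ C\rho^2\e^{-2\tau-2x(a)}\sum_{q\ge\ell}\e^{-q/\sqrt\ell}(x(a)+q)q^2. \]
Both bounds are at most $C\rho^2\e^{-2\tau}\mathcal N$.

(ii) Write $f^z(\zeta)=\log|\zeta-z|+k(z,\zeta)$ on $RQ$. Then $E_a(z)=\xi(r_z)$, where on $RQ$
\[ r_z(\zeta)=(1-\chi(\zeta-a))\Big(\log\frac{|\zeta-z|}{|\zeta-a|}+\min\Big\{0,\log\frac{|\zeta-a|}{\e^\ell}\Big\}\Big)+k(z,\zeta)-k(a,\zeta). \]
Let $z\in B_{2\rho}(a)$. The term with the minimum has gradient $O(\e^{-\ell})$, supported on an area $O(\ell^{-6}\e^{2\ell})$. The other terms have gradient $O(\ell^6\rho(\e^\ell+|\zeta-a|)^{-2})$. Hence $\la r_z,r_z\ra\le C\ell^{-6}$ and $\|r_z\|_*\le\ell^C\e^{-\ell/3}$. For $s\le T$, the number $-\la r_z,f_s^a\ra$ is the mean of $r_z$ over $\partial B_{\e^{\tau-s}}(a)$, which is $O(\rho/R)$. So Lemma~\ref{l:spine} applies to $g=\gamma f_T^a\pm\ell^3r_z$.

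The functions $\e^{\pm\ell^3E_a}$ are subharmonic, and $\e^{\gamma(\ell-v)}\ge1$ on $\mathcal B_\ell$. So the indicator of our event is at most $C\e^{-\ell^2}$ times the mean of $\sum_\pm\e^{\gamma(\ell-v)\pm\ell^3E_a(z)}\one_{\mathcal B_\ell}$ over $z\in B_{2\rho}(a)$. Its probability is therefore at most $C\e^{-\ell^2+2\ell}\e^{-\gamma^2T/2-\gamma x(a)}x(a)\ell^2T^{-3/2}$.
\end{proof}

If $|E_a|\le1/\ell$ on $B_\rho(a)$, then $\mathcal H(a)$ lies between the events $\{\Theta_a>2\ell+v\pm2/\ell\}$. We therefore consider
\begin{align*}
\mathcal G^+(a)&=\{d_i\ge-2\kappa_i\text{ for all }i,\ \ v\le\ell,\ \ \Theta_a>2\ell+v-2/\ell\},\\
\mathcal G^-(a)&=\{d_i\ge\kappa_i\text{ for all }i,\ \ \ell^{2\alpha}\le v\le\ell,\ \ \Theta_a>2\ell+v+2/\ell\}.
\end{align*}

\begin{lemma}\label{l:first}
With $\nu(a)=\pi\rho^2\e^{-2\tau}x(a)\e^{-2x(a)}\varrho(a/R)^2$ we have
\begin{align*}
\P(\mathcal G^+(a))&\le\big((1+C\ell^{-\alpha})c_\ell+C\ell^{-3/10}\big)\nu(a),\\
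\P(\mathcal G^-(a))&\ge\big((1-C\ell^{-\alpha})c_\ell-\e^{-\ell^2}\big)\nu(a).
\end{align*}
\end{lemma}
\begin{proof}
Take $g=\gamma f_T^a$. By \eqref{e:cov},
\[ \P(\mathcal G^\pm)=(1+o(1))\,T^{3/2}\e^{-2T-2x(a)}\varrho(a/R)^2\,\E_g[\e^{\gamma v};\mathcal G^\pm]. \]
Divide the range of $v$ into intervals of length at most $1/\ell$. On each of them apply Proposition~\ref{p:compare}(ii) to $X_0(a)$, the increments of $X_{s_i}(a)$, and $\Theta_a$.

The variable $\Theta_a$ depends on the points in $B_{(1-\ell^{-6})\e^\ell}(a)$. The increments are constant on $B_{\e^\ell}(a)$, and $\nabla f_0^a=O(1/R)$. Hence $\eps\le\e^{-c\ell}$ and $\eps_*\le\e^{-\ell^3}$. As in Lemma~\ref{l:spine}, $\Pi(\mathcal A_0)\le Cx(a)\ell^2T^{-3/2}$. So the additive errors contribute at most $\e^{-\ell^2}\nu(a)$ in total.

In the Gaussian model, $(d_i)$ is a Brownian motion independent of $\Theta'$. It starts at $x(a)$ plus a Gaussian variable of bounded mean and variance, and $x(a)\ge\ell$. By Lemma~\ref{l:ballot}(ii), the range $\ell^{2\alpha}\le v\le\ell$ contributes $(1+O(\ell^{-\alpha}))\nu(a)\int v\phi_\ell(v)\d v$, where the limits of integration are moved by $O(1/\ell)$. For $\mathcal G^-$ this integral is at least $c_\ell$. For $\mathcal G^+$ it is at most $c_\ell+C\ell^{-3/10}$, by Lemma~\ref{l:local}.

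For $\mathcal G^+$ there remains the range $-3\ell^\alpha\le v\le\ell^{2\alpha}$. By Lemmas~\ref{l:ballot}(i) and~\ref{l:local}, it contributes at most $C\ell^{4\alpha-1/2}\nu(a)=C\ell^{-3/10}\nu(a)$.
\end{proof}

Now put
\[ \mathcal G(a)=\mathcal H(a)\cap\{d_i\ge\kappa_i\text{ for all }i,\ \ell^{2\alpha}\le v\le\ell\},\qquad\Lambda=\frac1{\pi\rho^2}\int\one_{\mathcal G(a)}\dd a, \]
the integral being over all $a$ with $B_\rho(a)\subset RA$.

\begin{lemma}\label{l:second}
$\E\Lambda^2\le(1+1/\ell)^2\,\E\Lambda+C\mathcal N$.
\end{lemma}
\begin{proof}
Write $\Lambda^2$ as an integral over pairs $(a,a')$. If $\mathcal G(a)$ occurs, choose a high point $z\in B_\rho(a)$. The points $a'\in B_{\rho+\rho/\ell}(z)$ contribute at most $(1+1/\ell)^2\Lambda$ in total. For any other $a'$, the event $\mathcal G(a')$ provides a high point at distance at least $\rho/\ell$ from $z$. By \eqref{e:high}, the remaining part of $\Lambda^2$ is at most
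\begin{equation}\label{e:pair}
\frac C{\rho^4}\int\e^{\gamma(X_*(w)+X_*(w')-2m_\tau-x(a)-x(a'))}\one_{\mathcal G(a)\cap\mathcal G(a')}.
\end{equation}
Here we integrate over $a$, $a'$, $w\in B_{2\rho}(a)$ and $w'\in B_{2\rho}(a')$ with $|w-w'|\ge\rho/2\ell$.

Put $s=\tau-\log|w-w'|\le T+C\log\ell$. Let $j$ be the least index with $s_j\ge s+3$, or $j=n$ if there is none. Take
\[ g=\gamma(f_*^w+f_*^{w'})-\tfrac\gamma2(f^a_{s_j}+f^{a'}_{s_j}). \]
By \eqref{e:cov}, $\la g,g\ra\le\gamma^2(2\tau-s_j)+C\log\ell$. Moreover $\la g,f^a_{s_i}\ra=\gamma s_i+O(1)$ for all $i$, and likewise at $a'$. The exponent in \eqref{e:pair} equals
\[ \xi(g)-\gamma^2(2\tau-s_j)-\tfrac\gamma2\big(x(a)+x(a')\big)-\tfrac\gamma2\big(d_j(a)+d_j(a')\big). \]
The pairs $(w,w')$ with a given $j$ have volume at most $C\e^{4\tau-2s_j}$. So the expectation of \eqref{e:pair} is at most
\[ \ell^C\e^{-2x_0}\sum_j\tau^{\frac32(2-s_j/\tau)}S_j,\qquad S_j=\sup\E_g\Big[\e^{-\frac\gamma2(d_j(a)+d_j(a'))};\mathcal G(a)\cap\mathcal G(a')\Big], \]
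the supremum being over the configurations $(a,a',w,w')$ with this $j$.

Let $s_j\ge T/2$. Since $\mathcal G(a)\subset\mathcal B_\ell$, Lemma~\ref{l:spine} gives $S_j\le C\e^{-\kappa_j}x_0\ell^2T^{-3/2}$. Also $\tau^{1-s_j/\tau}\le\tau-s_j=\kappa_j^{1/\alpha}$, because $(\log u)/u$ decreases for $u\ge3$.

Let $s_j<T/2$. The discs of radius $\e^{\tau-s_j}$ around $a$ and $a'$ are disjoint. So the increments after time $s_j$ at both points form one orthogonal family. Suppose that $d_j(a)\in[p,p+1)$ and $d_j(a')\in[p',p'+1)$, where $p,p'\ge\kappa_j-1$. After time $s_j$ both depths stay positive and end below $\ell$. Proposition~\ref{p:compare}(i) and Lemma~\ref{l:ballot}(i), applied to two independent walks, bound the $\P_g$-measure of this event by $Cpp'\ell^4T^{-3}$. Summing over $p,p'$ gives $S_j\le C\e^{-\kappa_j}\ell^4T^{-3}$.

In both cases the powers of $\tau$ cancel. The total is at most
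\[ \ell^Cx_0\e^{-2x_0}\sum_j\kappa_j^C\e^{-\kappa_j}\le C\mathcal N.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tail}]
Write $I=I(A,x)$ and $p_\tau=p_\tau(A,x)$. Let $\mathcal E$ be the event that $\mathcal M_{s_i}\le\gamma s_i+x_0+\kappa_i$ for all $i$. By Proposition~\ref{p:upper}, $\P(\mathcal E^c)\le C\mathcal N$. On $\mathcal E$ we have $\bar d_i\ge-\kappa_i$ at all points within distance $\rho$ of $RA$. A high point $z\in RA$ makes $\mathcal H(a)$ occur for all $a\in B_\rho(z)$. So Lemma~\ref{l:negligible} gives
\[ p_\tau\le C\mathcal N+\frac1{\pi\rho^2}\int_{RA+B_\rho(0)}\P(\mathcal G^+(a))\dd a. \]

Conversely, $\Lambda>0$ implies that $RA$ contains a high point. Lemmas~\ref{l:negligible}(ii) and~\ref{l:first}, together with $|\partial A|=0$, give
\begin{equation}\label{e:lower}
\liminf_{\tau\to\infty}\E\Lambda\ge\big((1-C\ell^{-\alpha})c_\ell-C\e^{-\ell^2/2}\big)I.
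\end{equation}
By Lemma~\ref{l:second}, $p_\tau\ge2\E\Lambda-\E\Lambda^2\ge(1-3/\ell)\E\Lambda-C\mathcal N$. Together with Lemma~\ref{l:first} for $\mathcal G^+$, we obtain for all $x_0\ge\ell$
\begin{equation}\label{e:twosided}
\limsup_{\tau\to\infty}|p_\tau-c_\ell I|\le C\ell^{-\alpha}(1+c_\ell)I+Cx_0\e^{-2x_0-\ell^\alpha/4}.
\end{equation}

Take $A=Q'$ and $x\equiv x_0$, so that $I\asymp x_0\e^{-2x_0}$. Then \eqref{e:twosided} and Proposition~\ref{p:upper} show that $c_\ell$ is bounded. Applying \eqref{e:twosided} with two values of $\ell$ and the same $x_0$ shows that $c_\ell$ has a limit $c_*$ as $\ell\to\infty$. This limit does not depend on $b$. The choice $\ell=x_0$ in \eqref{e:twosided} now gives the asserted estimate for all $A$ and $x$.

To see that $c_*>0$, return to $A=Q'$ and $x\equiv x_0$, and fix one large $\ell$. Since $c_\ell\ge\e^{-C\ell}$, \eqref{e:lower} gives $\E\Lambda\ge c(\ell)I$ for large $\tau$. Lemma~\ref{l:second} then gives $p_\tau\ge(\E\Lambda)^2/\E\Lambda^2\ge c'(\ell)I$, where $c'(\ell)>0$ does not depend on $x_0$. Let $x_0\to\infty$.
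\end{proof}

\section{The maximum for a polynomial curve}
\subsection{The general result}
We return to the matrix model. Let $U\subset D_+$ be compact, with non-empty interior and $|\partial U|=0$.

For $b\ge20$ and large $r$, tile the plane by translates of $\e^{-r}Q$. Shift the tiling by a uniform random vector, independent of everything else. Let $Q_i$ be the tiles which meet $U$. Let $Q_i'$ be their inner squares, $G_i$ their Green functions and $\varrho_i$ their conformal radii. For $z\in Q_i$ put
\[ h_z=\log|z-\cdot|+G_i(z,\cdot). \]
This function is Lipschitz and is harmonic in every tile. Let $H(z)=\Phi(h_z)$, defined as the limit over mollifications of $h_z$. It is a Gaussian field with constant mean, and it is harmonic in each tile. Define
\[ Z_{r,b}=\sum_i\int_{U\cap Q_i'}(2r-H)_+\,\e^{2H}\varrho_i^2\dd z,\qquad\mathsf m_N=\log\frac N{t_0}-\frac34\log\log\sqrt N. \]

\begin{theorem}\label{t:main}
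There is a random variable $Z$ with $0<Z<\infty$ almost surely, whose law depends only on $D_+$ and $U$, such that for all $y\in\R$
\[ \lim_{N\to\infty}\P\Big(\sqrt2\max_U\psi_N\le\mathsf m_N+y\Big)=\E\exp\big(-c_*Z\e^{-2y}\big). \]
Here $c_*>0$ is the absolute constant of Theorem~\ref{t:tail}. The variable $Z$ is the limit in law of $Z_{r,b}$ as $b\to\infty$, with $r$ growing sufficiently fast in terms of $b$.
\end{theorem}

Thus $2(\sqrt2\max_U\psi_N-\mathsf m_N)$ converges in law to $\log(c_*Z)$ plus an independent standard Gumbel variable. The quantities $Z_{r,b}$ have the form of a derivative martingale. One therefore expects $Z$ to be the mass of $U$ under the critical multiplicative chaos \cite{DRSV} of the limiting field, but we do not prove this identification.

\subsection{Decomposition into squares}
Fix $r$, $b$ and the shift. Put $\tau=\log R_N-r$, so that $m_\tau=\mathsf m_N-2r+o(1)$. Let $x_i$ be the restriction of $2r+y-H$ to $Q_i'$. In $p_\tau$ and $I$ we identify $Q_i$ with $Q$ by translation and scaling.

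\begin{lemma}\label{l:markov}
Let $A_i\subset Q_i'$ be closed and $\eps>0$. Up to $o(1)$ as $N\to\infty$, the probability that $\sqrt2\psi_N\le\mathsf m_N+y$ on $\bigcup A_i$ lies between the two numbers
\[ \E\prod_i\big(1-p_\tau(A_i,x_i\pm\eps)\big). \]
\end{lemma}
\begin{proof}
On $Q_i$ we have $\sqrt2\psi_N(z)=H_N(z)-\xi_N(G_i(z,\cdot))$, where $H_N(z)=\xi_N(h_z)$.

We first show that $H_N\to H$ in law in $C(\bigcup Q_i')$. Mollifying $h_z$ changes it by a function which is supported in a square inside $D_+$ and has arbitrarily small Dirichlet norm, locally uniformly in $z$. The linear statistic of this difference is harmonic in $z$. By \eqref{e:variance} and Proposition~\ref{p:reduction}, it is small in probability, uniformly on $Q_i'$.

For the mollified functions, Proposition~\ref{p:clt} gives convergence of the finite-dimensional distributions. Their variances are locally bounded in $z$ by Lemma~\ref{l:subgauss}, and their means by the Banach--Steinhaus theorem. Harmonicity in $z$ then gives tightness. By Lemma~\ref{l:subgauss}, the joint Laplace transforms of the variables $H_N(z)$ also converge.

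Next, multiply $G_i(z,\cdot)$ by a cut-off which vanishes near $\partial Q_i$ and equals one outside a thin boundary strip. The part removed has Dirichlet norm tending to zero with the width of the strip. As before, its linear statistic is small in probability, uniformly on $Q_i'$, both in the matrix model and in the Ginibre process. The truncated fields depend on the points in disjoint closed squares, near which every $h_z$ is harmonic.

Let $\mathcal F_i$ be events, possibly depending on $N$, determined by the points in these smaller squares. Let $f$ be a real linear combination of the $h_z$. Proposition~\ref{p:reduction} gives
\[ \E\Big[\e^{\xi_N(f)};\bigcap_i\mathcal F_i\Big]=\E\,\e^{\Phi(f)}\prod_i\P_{\mathrm{Gin}}(\mathcal F_i)+o(1), \]
where $\P_{\mathrm{Gin}}$ refers to the scaled Ginibre process. Laplace transforms determine the subsequential limits of the tight measures $\P(H_N\in\cdot\,,\bigcap_i\mathcal F_i)$. So for every continuity set $\mathcal C$ of the law of $H$,
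\[ \P\Big(H_N\in\mathcal C,\ \bigcap_i\mathcal F_i\Big)=\P(H\in\mathcal C)\prod_i\P_{\mathrm{Gin}}(\mathcal F_i)+o(1). \]
Cover all but an arbitrarily small part of the law of $H$ by finitely many disjoint continuity sets of diameter less than $\eps/4$. On each, compare the threshold with a fixed continuous function and apply the last formula. Finally, let the width of the strip tend to zero.
\end{proof}

Let $\underline x_i$ be the minimum of $x_i$ and $o_i$ its oscillation. Call a tile \emph{typical} if $\underline x_i\ge\max\{r^{1/10},o_i\}$. Put $\varphi(u)=u$ for $u\ge1$ and $\varphi(u)=\e^{2u}$ for $u<1$.

\begin{lemma}\label{l:typical}
For fixed $b$ and $y$, uniformly in the shift,
\[ \E\sum_i\e^{-2\underline x_i}\le C,\qquad\E\sum_{i\text{ not typical}}\varphi(\underline x_i)\e^{-2\underline x_i}\le Cr^{-3/10}. \]
\end{lemma}
\begin{proof}
Let $a_i$ be the centre of $Q_i$. Fix $\delta_0>0$ so small that $B_{2\delta_0}(a_i)\subset D_+$ for all $i$ and all large $r$. Put
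\[ k_i(\zeta)=\log\big(\min\{\max\{|\zeta-a_i|,2b\e^{-r}\},\delta_0\}/\delta_0\big). \]
Then $W_i=\Phi(k_i)$ is centred with variance $r+O(1)$.

For $z\in Q_i$, the function $h_z-k_i$ has constant circular means on the annulus which supports $\nabla k_i$. Hence $H_i'=H-W_i$ on $Q_i$ is independent of $W_i$. On this annulus $|\nabla(h_z-k_i)|\le C\e^{-r}|\zeta-a_i|^{-2}$. The inner disc contributes a bounded Dirichlet norm by scaling. So $H_i'$ has bounded mean and variance on a concentric square slightly larger than $Q_i'$. As it is harmonic, $\sup_{Q_i'}|H_i'|$ has uniformly Gaussian tails.

We have $\underline x_i=2r+y-W_i-\max_{Q_i'}H_i'$, and $o_i$ depends only on $H_i'$. Reweighting by $\e^{2W_i}$ gives $\E\,\e^{-2\underline x_i}\le C\e^{-2r}$. The reweighted density of $W_i$ is at most $Cr^{-1/2}$. So the $i$-th term of the second sum has expectation at most
\[ C\e^{-2r}r^{-1/2}\,\E\Big[\e^{2\max H_i'}\int_{-\infty}^{\max\{r^{1/10},o_i\}}\varphi(u)\d u\Big]\le C\e^{-2r}r^{-3/10}. \]
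There are $O(\e^{2r})$ tiles.
\end{proof}

\subsection{The proof of Theorem \ref{t:main}}
Let $F_N(y)=\P(\sqrt2\max_U\psi_N\le\mathsf m_N+y)$. We first show that these distribution functions are tight.

Finitely many inner squares of one fixed size, taken from several tilings, cover $U$. Lemma~\ref{l:markov} and Proposition~\ref{p:upper} then give $\liminf_NF_N(y)\to1$ as $y\to\infty$.

By Theorem~\ref{t:tail} there are constants $x_0$ and $c_0>0$ with $p_\tau(Q',x_0)\ge c_0$ for large $\tau$. Given $p$, choose $r$ so large that $U$ contains $p$ inner squares. Lemma~\ref{l:markov} gives
\[ \limsup_NF_N(y)\le(1-c_0)^p+\P\big(2r+y+1-\min H>x_0\big). \]
Letting $y\to-\infty$ and then $p\to\infty$ completes the proof of tightness.

Now fix $b$ and $y$, and put $A_i=U\cap Q_i'$. Let $Z_i$ be the $i$-th term of $Z_{r,b}$. On a typical tile we have $\underline x_i\le x_i\le2\underline x_i$, and scaling gives
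\[ I(A_i,x_i)=\e^{-2y}\int_{A_i}(2r+y-H)\e^{2H}\varrho_i^2\dd z=(1+O(r^{-1/10}))\,\e^{-2y}Z_i. \]
By Theorem~\ref{t:tail}, there are deterministic numbers $\omega_r\to0$ such that on every typical tile
\[ \limsup_{\tau\to\infty}\big|p_\tau(A_i,x_i)-c_*\e^{-2y}Z_i\big|\le\omega_r\big(Z_i+\e^{-2\underline x_i}\big). \]
On these tiles, Proposition~\ref{p:upper} shows that $p_\tau(A_i,x_i)$ is uniformly small for large $r$.

On the other tiles, both $Z_i$ and $p_\tau(A_i,x_i)$ are at most $C\varphi(\underline x_i)\e^{-2\underline x_i}$, again by Proposition~\ref{p:upper}. By Lemma~\ref{l:typical}, their total contribution tends to zero in probability as $r\to\infty$, and so does $\omega_r\sum_i\e^{-2\underline x_i}$. Since $c_*>0$ and $\sup_{u\ge0}|\e^{-(1+\eps)u}-\e^{-u}|=O(|\eps|)$, we obtain
\[ \lim_{r\to\infty}\limsup_{\tau\to\infty}\Big|\E\prod_i\big(1-p_\tau(A_i,x_i)\big)-\E\exp\big(-c_*\e^{-2y}Z_{r,b}\big)\Big|=0. \]
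The last expectation is Lipschitz in $y$, uniformly in $r$ and $b$. So the shift $\eps$ in Lemma~\ref{l:markov} may be sent to zero.

Because the tiling is shifted at random, a point where $\psi_N$ attains its maximum on $U$ lies outside $\bigcup Q_i'$ with probability at most $20/b$. Therefore
\[ \limsup_{r\to\infty}\limsup_{N\to\infty}\Big|F_N(y)-\E\exp\big(-c_*\e^{-2y}Z_{r,b}\big)\Big|\le\frac{20}b. \]
As $b$ is arbitrary, $F_N(y)$ converges to a limit $F(y)$ for every $y$.

If $b\to\infty$ and $r$ grows sufficiently fast, the Laplace transforms of $Z_{r,b}$ at $c_*\e^{-2y}$ converge to $F(y)$, first for rational $y$ and then for all $y$. Hence $Z_{r,b}$ converges in law on $[0,\infty]$ to a variable $Z$ with $F(y)=\E\exp(-c_*Z\e^{-2y})$. Tightness gives $F(-\infty)=0$ and $F(\infty)=1$, that is, $0<Z<\infty$ almost surely. The law of $Z_{r,b}$, and hence that of $Z$, involves only $\Phi$ and $U$. \qed

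\begin{thebibliography}{KKMWZ}
\bibitem[AHM1]{AHM1} Y.~Ameur, H.~Hedenmalm and N.~Makarov, \emph{Berezin transform in polynomial Bergman spaces}, Comm. Pure Appl. Math. 63 (2010), 1533--1584.
\bibitem[AHM2]{AHM2} Y.~Ameur, H.~Hedenmalm and N.~Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015), 1157--1201.
\bibitem[ABB]{ABB} L.-P.~Arguin, D.~Belius and P.~Bourgade, \emph{Maximum of the characteristic polynomial of random unitary matrices}, Comm. Math. Phys. 349 (2017), 703--751.
\bibitem[ABR]{ABR} L.-P.~Arguin, P.~Bourgade and M.~Radziwi{\l}{\l}, \emph{The Fyodorov--Hiary--Keating conjecture I, II}, arXiv:2007.00988, arXiv:2307.00982.
\bibitem[BDHK]{BDHK} P.~Bourgade, G.~Dubach, L.~Hartung and A.~Keles, \emph{Fisher--Hartwig asymptotics for non-Hermitian normal matrices}, preprint, 2025.
\bibitem[Br]{Br} M.~Bramson, \emph{Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc. 44 (1983), no.~285.
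\bibitem[BDZ]{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni, \emph{Convergence in law of the maximum of the two-dimensional discrete Gaussian free field}, Comm. Pure Appl. Math. 69 (2016), 62--123.
\bibitem[CMN]{CMN} R.~Chhaibi, T.~Madaule and J.~Najnudel, \emph{On the maximum of the C$\beta$E field}, Duke Math. J. 167 (2018), 2243--2345.
\bibitem[CL]{CL} G.~Cipolloni and B.~Landon, \emph{Maximum of the characteristic polynomial of i.i.d. matrices}, arXiv:2405.05045.
\bibitem[DRSV]{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas, \emph{Critical Gaussian multiplicative chaos: convergence of the derivative martingale}, Ann. Probab. 42 (2014), 1769--1808.
\bibitem[E]{E} P.~Elbau, \emph{Random normal matrices and polynomial curves}, arXiv:0707.0425.
\bibitem[EF]{EF} P.~Elbau and G.~Felder, \emph{Density of eigenvalues of random normal matrices}, Comm. Math. Phys. 259 (2005), 433--450.
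\bibitem[FHK]{FHK} Y.~Fyodorov, G.~Hiary and J.~Keating, \emph{Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function}, Phys. Rev. Lett. 108 (2012), 170601.
\bibitem[H]{H} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem[KKMWZ]{KKMWZ} I.~Kostov, I.~Krichever, M.~Mineev-Weinstein, P.~Wiegmann and A.~Zabrodin, \emph{The $\tau$-function for analytic curves}, in: Random matrix models and their applications, MSRI Publ. 40 (2001), 285--299.
\bibitem[L]{L} G.~Lambert, \emph{Maximum of the characteristic polynomial of the Ginibre ensemble}, Comm. Math. Phys. 378 (2020), 943--985.
\bibitem[LLZ]{LLZ} G.~Lambert, T.~Lebl\'e and O.~Zeitouni, \emph{Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, Electron. J. Probab. 29 (2024).
\bibitem[Ly]{Ly} E.~Lytvynov, \emph{Fermion and boson random point processes as particle distributions of infinite free Fermi and Bose gases of finite density}, Rev. Math. Phys. 14 (2002), 1073--1098.
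\bibitem[PZ1]{PZ1} E.~Paquette and O.~Zeitouni, \emph{The maximum of the CUE field}, Int. Math. Res. Not. (2018), 5028--5119.
\bibitem[PZ2]{PZ2} E.~Paquette and O.~Zeitouni, \emph{The extremal landscape for the C$\beta$E ensemble}, Forum Math. Sigma 13 (2025).
\bibitem[P]{P} L.~Peilen, \emph{On the maximum of the potential of a general two-dimensional Coulomb gas}, preprint, 2024.
\bibitem[RV]{RV} B.~Rider and B.~Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007), rnm006.
\bibitem[V]{V} J.~Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985), 183--216.
\bibitem[WW]{WW} C.~Webb and M.~D.~Wong, \emph{On the moments of the characteristic polynomial of a Ginibre random matrix}, Proc. Lond. Math. Soc. 118 (2019), 1017--1056.
\end{thebibliography}

\end{document}
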